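\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Sbar}{\overline{S}}
\newcommand{\Hbar}{\overline{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Heights of Calabi-Yau varieties in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the finite Artin-Mazur heights that occur, modulo a sufficiently large prime $p$, in a locally complete family of Calabi-Yau varieties of dimension $n\geq 3$ with big monodromy. Every value from $1$ to the upper bound $h^{n-1,1}+1$ is attained. In particular, there are smooth quintic threefolds of each height $1,\dots,102$. We also count the fibers of maximal height asymptotically in $p$. The leading coefficient is the Weil-Petersson volume of the base.
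\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}

Let $X$ be a Calabi-Yau variety of dimension $n$, that is, a smooth projective variety with trivial canonical bundle and
$$H^i(X,\OO_X)=0,\qquad 0<i<n.$$
Over an algebraically closed field of characteristic $p$, Artin and Mazur \cite{AM} attach to $X$ a one-dimensional formal group with tangent space $H^n(X,\OO_X)$. Its height
$$h(X)\in\{1,2,\dots\}\cup\{\infty\}$$
is called the height of $X$. A finite height satisfies the bound
\begin{equation}\label{bound}
h(X)\leq \dim H^{n-1}(X,\Omega^1_X)+1
\end{equation}
of van der Geer and Katsura \cite{GK2}.

Which heights occur in a given deformation class? For elliptic curves the answer is classical, and Deuring's mass formula counts the curves of height $2$. For $K3$ surfaces, the height strata of the moduli space are well understood \cite{GK1,Og1}. In higher dimension the question has been open, to our knowledge, even for the quintic threefold, where (\ref{bound}) reads $h\leq 102$. Each height stratum is cut out in the previous one by a single equation. However, the moduli space is not compact, and the solutions might all be singular varieties or varieties of infinite height.

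In this paper, we answer the question for finite heights when $p$ is large and the monodromy is big. We show that the boundary and the fibers of infinite height account for a fraction of the solutions which tends to zero as $p$ grows.

\subsection{Heights in a complete family}

Let $S$ be a smooth connected quasi-projective variety of dimension $m\geq 1$ over $\Qbar\subset\mathbb{C}$, and let
$$f:\mathcal{X}\rightarrow S$$
be a smooth projective family of Calabi-Yau varieties of dimension $n\geq 3$. We assume throughout the following two conditions.
\begin{enumerate}
\item The family is \textit{locally complete}: the Kodaira-Spencer map is an isomorphism at every point. In particular, $m=h^{n-1,1}$.
\item The family has \textit{big monodromy}: the Zariski closure of the monodromy group on the primitive part of $H^n$ contains the symplectic group if $n$ is odd, and the special orthogonal group if $n$ is even.
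\end{enumerate}
Choose a model of $f$ over the integers of a number field, with finitely many primes inverted. For large $p$, a place of $\Qbar$ above $p$ gives a family over $k=\overline{\mathbb{F}}_p$. All our statements are uniform in the choice of this place.

\begin{thm}\label{mainthm}
For all sufficiently large $p$, the finite heights of the fibers of $\mathcal{X}_k\rightarrow S_k$ are exactly
$$1,2,\dots,m+1.$$
For each of these values $h$, the locus of fibers of height $h$ is smooth of pure dimension $m+1-h$.
\end{thm}

The hypotheses hold for complete intersections in projective space.

\begin{cor}\label{cicor}
Fix a multidegree of Calabi-Yau complete intersections of dimension $n\geq 3$. For all sufficiently large $p$, there are smooth complete intersections of this multidegree over $\overline{\mathbb{F}}_p$ of every height $1,\dots,h^{n-1,1}+1$. In particular, there are smooth quintic threefolds of every height $1,\dots,102$.
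\end{cor}

By a theorem of Yobuko \cite{Yo}, the same statements hold for the quasi-$F$-split height. Some condition on monodromy is necessary. For instance, there are crepant resolutions of $(E_1\times E_2\times E_3)/(\mathbb{Z}/2)^2$ with $m=3$ and $H^3=\bigotimes H^1(E_i)$, and these have height $1$, $2$ or $\infty$.

\subsection{Fibers of maximal height}

Let $\omega_{\mathrm{WP}}$ be the first Chern form of $f_*\Omega^n_{\mathcal{X}/S}$ with its Hodge metric. This is the Weil-Petersson form, and the volume
$$\vol(S)=\int_{S(\mathbb{C})}\omega_{\mathrm{WP}}^m$$
is finite and positive. We deduce Theorem \ref{mainthm} from an asymptotic analogue of Deuring's formula.

\begin{thm}\label{countthm}
There is a dense open subset $U_0\subset S$ such that, for every dense open subset $U\subset U_0$ defined over $\Qbar$,
$$\#\{x\in U(k)\ :\ h(\mathcal{X}_x)=m+1\}=\big(\vol(S)+o(1)\big)\,p^{m(m+1)/2}$$
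as $p\rightarrow\infty$. Moreover, for large $p$, only finitely many fibers over $U_0(k)$ have infinite height.
\end{thm}

The left-hand side counts distinct points, without multiplicities. Since the leading term does not depend on $U$, the fibers of maximal height do not accumulate on any fixed proper subvariety of $U_0$. We do not obtain an explicit lower bound for $p$, and we do not decide whether infinite height occurs for every large $p$.

\subsection{Relation to other work}

Previous existence results in dimension at least three come from particular equations. Van der Geer and Katsura \cite{GK2} treat varieties of Fermat and Kummer type, and Goto \cite{Go} treats weighted Delsarte threefolds. Kawakami, Takamatsu and Yoshikawa \cite{KTY} give a Fedder-type criterion for the height and use it to find examples of large height in characteristic $2$, including a quintic threefold of height $60$.

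The local theory in section \ref{strata} follows Ogus \cite{Og1,Og2} and van der Geer and Katsura \cite{GK1,GK2}. The cycle classes computed for $K3$ surfaces in \cite{GK1} suggest the count $\vol(S)\prod_{i=1}^m(p^i-1)$, which has the leading term of Theorem \ref{countthm}. The method of compactifying strata inside flag bundles is due to Ekedahl and van der Geer \cite{EG}.

Our input from characteristic zero is the Ax-Schanuel theorem \cite{BCFN,BT}. Urbanik \cite{Ur} transferred such statements to large characteristic by means of finite jets, and Urbanik and Yang \cite{UY} prove upper bounds, uniform in $p$, for the dimensions of supersingular loci. For nonemptiness we need, in addition, estimates that remain valid at the boundary. These are in the spirit of the multiplicity operators of \cite{BN}. The plan of showing that the boundary contributes a lower order term in $p$ is modelled on Hrushovski's twisted Lang-Weil estimate \cite{Hr}. To control the fibers of infinite height we use Stepanov's method of auxiliary polynomials \cite{St}. The resulting estimate resembles the bounds for greatest common divisors in \cite{CZ}.

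\subsection{Outline}

In section \ref{strata}, we describe the height strata in terms of de Rham cohomology and reduce everything to Theorem \ref{countthm}. In section \ref{leaves}, we extract finitely many algebraic identities from the Ax-Schanuel theorem. In section \ref{compact}, we compactify the strata and bound the orders of vanishing of their equations. Finally, in section \ref{count}, we compute the degrees of the strata inductively and prove Theorem \ref{countthm}.

\section{Height strata}\label{strata}

We first express the height through the relative position of the Hodge and conjugate filtrations. Local completeness then implies that the strata of finite height are smooth.

\subsection{Notation}

Let $H$ be the $n$-th de Rham cohomology bundle on $S$, with Gauss-Manin connection $\nabla$ and Hodge filtration $\Fil^\bullet$. We write
$$\Hbar=H/\Fil^2,\qquad E=\Fil^1/\Fil^2,\qquad L_0=H/\Fil^1.$$
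These bundles have ranks $m+1$, $m$ and $1$. The image in $\Hbar$ of a vector $c\in H$ is denoted by $\bar c$. The connection induces a map
$$\theta:T_S\rightarrow \mathcal{H}om(E,L_0).$$
By Serre duality, $\theta$ is identified with the Kodaira-Spencer map, so it is an isomorphism.

Let $V\subset H$ be the primitive part, with its nondegenerate cup product form. By an \textit{isotropic subspace} we always mean an isotropic subspace of a fiber of $V$. Put
$$F=\Fil^n,\qquad F'=\Fil^{n-1}.$$
Since $H^2(\Omega^n)=0$, we have $F'\subset V$, and since $n\geq 3$, the subbundle $F'$ is isotropic. Duality gives
$$\Hbar=(F')^\vee,\qquad V\cap\Fil^1=F^\perp,\qquad V\cap \Fil^2=(F')^\perp.$$

Any finite collection of varieties, morphisms and polynomial identities over $\Qbar$ can be reduced modulo all large primes. Inclusions between closed subsets persist under reduction, and so do smoothness, ampleness and intersection numbers. We use these facts without further comment. In particular, we may assume that all fibers in characteristic $p$ have the same Hodge and de Rham numbers as in characteristic zero. Their crystalline cohomology is then torsion-free.

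\subsection{Conjugate filtration}

Over $S_k$, the first two steps of the conjugate filtration are horizontal subbundles $D_0\subset D_1\subset H$. The inverse Cartier operator gives isomorphisms
\begin{equation}\label{cartier}
L_0^{(p)}\cong D_0,\qquad E^{(p)}\cong D_1/D_0,
\end{equation}
where the superscript denotes pullback by the absolute Frobenius. They are horizontal for the canonical connections on Frobenius pullbacks \cite[2.3]{Ka}.

The subbundle $D_1$ lies in $V$ and is isotropic. Indeed, the conjugate filtration is multiplicative, and the vanishing of $h^{2,0}$ and $h^{2,n}$, together with $n\geq3$, gives
$$D_1H^2=H^2,\qquad D_2H^{n+2}=0,\qquad D_2H^{2n}=0.$$

Given a subbundle $E'$ of the pullback of $E$ to a scheme over $S_k$, let
$$\Phi(E')\subset D_1$$
be the preimage of $E'^{(p)}$ under (\ref{cartier}). It is a horizontal subbundle of $H$ of rank $\operatorname{rk}E'+1$.

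\subsection{Height criterion}

Fix $x\in S(k)$ and put $C_0=0$. Whenever $C_j\subset\Fil^1$, let $E_j$ be its image in $E$ and set
$$C_{j+1}=\Phi(E_j).$$
This is an increasing sequence of subspaces of $H_x$, with $C_1=D_0$.

\begin{lemma}\label{criterion}
The height of $\mathcal{X}_x$ is the first $h$ for which $C_h\not\subset\Fil^1$. It is infinite if there is no such $h$.
\end{lemma}
\begin{proof}
Let $\mathsf{M}$ be the $n$-th crystalline cohomology of $\mathcal{X}_x$, with Frobenius $\varphi$. The Cartier module of the formal group is $H^n(W\OO)$, which rationally is the part of $\mathsf{M}$ of slopes less than $1$ \cite{AM,Il1}. Thus the smallest slope of $\varphi$ is $1-1/h$ if the height is $h<\infty$, and is at least $1$ if the height is infinite.

Put $\psi=\varphi/p$ and $\mathsf{M}^1=\{v\in\mathsf{M}:\psi v\in\mathsf{M}\}$. By Mazur's theorem \cite[Theorem 8.26]{BO}, the submodule $\mathsf{M}^1$ is the preimage of $\Fil^1$, and $\varphi$ and $\psi$ induce the two maps (\ref{cartier}). Choose $v_0\in\mathsf{M}\setminus\mathsf{M}^1$ and let $v_i=p\psi^iv_0$ for $i\geq1$. As long as $C_j$ is defined, the vectors $v_1,\dots,v_j$ lie in $\mathsf{M}$ and their reductions span $C_j$. Since $\mathsf{M}$ is generated by $\mathsf{M}^1$ and $v_0$, induction gives
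$$p\psi^j\mathsf{M}\subset p\mathsf{M}+\langle v_1,\dots,v_j\rangle.$$
If every $C_j$ lies in $\Fil^1$, the powers of $\psi$ are therefore bounded, and all slopes are at least $1$.

Otherwise, let $h$ be the first index with $C_h\not\subset \Fil^1$. The operator $p\psi^h$ preserves $\mathsf{M}$. It also preserves $\mathsf{M}^1$, since
$$p\psi^h\mathsf{M}^1\subset p\psi^{h-1}\mathsf{M}\subset\mathsf{M}^1.$$
It is bijective on $\mathsf{M}/\mathsf{M}^1$, because it sends $v_0$ to $v_h$. Hence its smallest slope is $0$, and the smallest slope of $\varphi$ is $1-1/h$.
\end{proof}

\subsection{Smoothness}

We define locally closed subschemes
$$S_k=Z_0\supset Z_1\supset\dots\supset Z_m$$
such that, on $Z_j$, the $C_i$ with $i\leq j$ are subbundles of $\Fil^1$ of rank $i$ which map isomorphically to subbundles $E_i\subset E$. Given $Z_j$, we have the bundle $C_{j+1}=\Phi(E_j)$ and the natural maps
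$$\sigma_j:C_{j+1}/C_j\rightarrow\Hbar/E_j,\qquad a_j:C_{j+1}/C_j\rightarrow L_0.$$
Let $Z_{j+1}$ be the zero scheme of $a_j$ in the open set where $\sigma_j\neq0$. Note that $\sigma_m=a_m$.

At a zero of $\sigma_j$ we have $E_{j+1}=E_j$, so the sequence $C_i$ stabilizes inside $\Fil^1$. Lemma \ref{criterion} therefore gives
\begin{equation}\label{loci}
\{h=j+1\}=Z_j\cap\{a_j\neq0\},\qquad \{h=\infty\}=\bigcup_{j=0}^m\big(Z_j\cap\{\sigma_j=0\}\big).
\end{equation}

\begin{lemma}\label{smooth}
The scheme $Z_j$ is empty or smooth of pure dimension $m-j$. Its tangent bundle consists of the vectors $\xi$ with $\theta(\xi)E_j=0$.
\end{lemma}
\begin{proof}
We use induction on $j$. On $Z_j$, let $c$ be a local section of $C_{j+1}$ generating $C_{j+1}/C_j$. Write $c=v+a_je_0$, where $v\in\Fil^1$ and $e_0$ lifts a generator of $L_0$. Since $C_{j+1}$ is horizontal, the image of $\nabla c$ in $L_0$ vanishes at the zeros of $a_j$. At such a point we obtain
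\begin{equation}\label{derivative}
da_j(\xi)=-\theta(\xi)\bar c.
\end{equation}
If $\sigma_j\neq0$, then $\bar c\notin E_j$, so this linear form is nonzero on the tangent space of $Z_j$. Its kernel is as claimed.
\end{proof}

\subsection{Reductions}\label{reductions}

Theorem \ref{countthm} implies Theorem \ref{mainthm}. Indeed, it shows that $Z_m$, and hence every $Z_j$, is nonempty, and that the height $m+1$ occurs. For $j<m$, the section $a_j$ has a simple zero along $Z_{j+1}$, so it does not vanish identically on $Z_j$. We conclude by (\ref{loci}) and Lemma \ref{smooth}.

For Corollary \ref{cicor}, consider the space of equations of smooth complete intersections $X\subset\mathbf{P}$ of the given multidegree. Its Kodaira-Spencer map is surjective, since $H^1(X,T_{\mathbf{P}}|_X)=0$ by the Euler sequence and $X$ is projectively normal. Its monodromy is big \cite{Be}, \cite[4.4]{De}. By the Lefschetz theorem for fundamental groups, a general linear section of dimension $h^{n-1,1}$ has the same monodromy. A dense open subset of this section is a locally complete family, to which Theorem \ref{mainthm} applies.

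It remains to prove Theorem \ref{countthm}. We may replace $S$ by a connected finite \'etale cover of a dense open subset, since both sides of the formula are multiplied by the degree. We may thus assume that the monodromy lies in $G=\mathrm{Sp}$ or $G=\mathrm{SO}$. By semistable reduction \cite{ALT}, we may also assume that $f$ extends to a projective semistable morphism over a smooth projective variety $\Sbar\supset S$ with normal crossings boundary.

The logarithmic Hodge cohomology sheaves of such a morphism are locally free, and the Hodge spectral sequence degenerates. In characteristic $p$ there is a logarithmic Cartier isomorphism. For both facts, see \cite{Il2}. For large $p$, the conjugate spectral sequence then degenerates by a comparison of ranks. It follows that $H$ and $\Fil^\bullet$ extend to a filtered bundle on $\Sbar$, and that $D_0$ and $D_1$ extend to subbundles on $\Sbar_k$ for which (\ref{cartier}) still holds. In particular, $\Phi$ is defined over $\Sbar_k$. We keep the same names for these extensions and set
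$$\lambda=-c_1(L_0).$$
In characteristic zero, $\lambda$ is the class of the canonical extension of $F$. It is nef \cite{Kw}, and by \cite{CKS,Ko} we have
$$\int_{\Sbar}\lambda^m=\vol(S).$$

\section{Leaves of the Gauss-Manin connection}\label{leaves}

In this section we work in characteristic zero. The aim is to prove Lemmas \ref{monic} and \ref{auxiliary}. Each involves only finitely many derivatives and so can be reduced modulo large primes.

\subsection{Ax-Schanuel}

We have $\operatorname{rk}V\geq 2m+2$. If $n$ is even, the inequality is strict. Otherwise $F'=V\cap\Fil^2$ would contain $V\cap\Fil^{n-2}$, and $F'$ would be horizontal by Griffiths transversality. In both cases, $G$ is almost simple and acts transitively on isotropic flags of any given type with dimensions at most $m+1$.

Let $P\rightarrow S_{\mathbb{C}}$ be the principal $G$-bundle of frames of $V$. The connection defines a foliation on $P$, and on every bundle of isotropic flags, whose leaves are locally graphs over $S$. We use the following form of the Ax-Schanuel theorem \cite[Theorem A]{BCFN}; see also \cite{BT}.

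\begin{thm}\label{AS}
Let $\mathcal{U}$ be an irreducible analytic germ contained in a leaf of $P$. Suppose that the monodromy of $V$ on the smooth locus of the Zariski closure of its image in $S$ is Zariski dense in $G$. Then the Zariski closure of $\mathcal{U}$ in $P$ has dimension at least $\dim\mathcal{U}+\dim G$.
\end{thm}

Call a point of $S(\mathbb{C})$ \textit{Hodge generic} if its Mumford-Tate group is the generic one. The other points lie in a countable union of proper subvarieties. Hence a constructible subset of $S$ without Hodge generic points is not dense.

\begin{cor}\label{expected}
Let $W$ be a subvariety of codimension at least $c$ in a bundle of isotropic flags as above. Let $\mathcal{U}$ be an irreducible analytic germ of positive dimension, contained in $W$ and in a leaf, and centered over a Hodge generic point. Then $\dim\mathcal{U}\leq m-c$.
\end{cor}
\begin{proof}
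The Zariski closure of the image of $\mathcal{U}$ in $S$ contains a Hodge generic point. By \cite{An}, its connected algebraic monodromy group is normal in $G$. This group is nontrivial by the theorem of the fixed part, since the period map is an immersion. It is therefore equal to $G$.

Evaluating frames on a fixed flag gives a smooth surjection from $P$ to the flag bundle which maps leaves locally isomorphically to leaves. Lift $\mathcal{U}$ to a leaf of $P$. The lift lies in the preimage of $W$, which has dimension at most $m+\dim G-c$. Now apply Theorem \ref{AS}.
\end{proof}

\subsection{Isotropic subspaces}

We will use the following observation. In a symplectic or orthogonal space, let $C$ be isotropic of dimension $i$. In the orthogonal case, assume that $C\neq C^\perp$. Then the isotropic lines contained in $C^\perp$ have codimension $i$ among all isotropic lines.

\begin{lemma}\label{codim}
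In the Grassmannian of isotropic $i$-planes in a fiber of $V$:
\begin{enumerate}
\item for $i\leq m+1$, the planes contained in $\Fil^1$ have codimension $i$;
\item for $i\leq m$, the planes which are contained in $\Fil^1$ and meet $\Fil^2$ nontrivially have codimension at least $m+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the observation, orthogonality is a condition of codimension $i$ on pairs consisting of an isotropic line and an isotropic $i$-plane. Since $G$ is transitive on isotropic lines, the planes orthogonal to $F$ have codimension $i$.

For the second statement, consider pairs $c\subset C$ with $c$ a line. They form a $\mathbf{P}^{i-1}$-bundle over the Grassmannian. It suffices to show that the conditions $c\subset (F')^\perp$ and $C\subset F^\perp$ have codimension at least $m+i$ in this bundle. The first condition has codimension $m+1$. If $c\neq F$, the second has codimension $i-1$, by the previous paragraph applied to $c^\perp/c$. The pairs with $c=F$ have codimension equal to the dimension of the variety of isotropic lines, which is at least $2m+1$.
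\end{proof}

\subsection{Monic relations}

Fix a finite cover of $\Sbar$ by affine charts $T$, each with \'etale coordinates $t_1,\dots,t_m$ and a frame of $H$. Let $N=\operatorname{rk}H$. We choose the frames so that the maps to $\Hbar$ and $L_0$ are the projections to the last $m+1$ coordinates and to the last coordinate. On $T\cap S$, write $\nabla=d-\omega$. Parallel transport from $x$ to the point with coordinates $t(x)+\tau$ has a Taylor series
$$\Psi(x,\tau)\in\mathrm{GL}_N\big(\OO(T\cap S)[[\tau_1,\dots,\tau_m]]\big),\qquad \Psi(x,0)=1.$$
Let $\Psi_q$ be its truncation in degrees at most $q$.

Fix $1\leq i\leq m$. For an $N\times i$ matrix $c$, let $\mathfrak{h}(c)$ be the ideal generated by the entries of its last row and the maximal minors of its last $m+1$ rows. These are equations for the locus in Lemma \ref{codim}(2). Given $\delta\in\OO(T)$ with $T_\delta\subset S$, let
$$\mathcal{T}\subset T_\delta\times\mathrm{GL}_N$$
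be the closed subscheme of pairs $(x,\gamma)$ such that the matrix $c$ formed by the first $i$ columns of $\gamma$ spans an isotropic subspace of $V_x$.

\begin{lemma}\label{monic}
There are $\delta\neq 0$, an integer $q\geq 1$, and monic polynomials $P_1,\dots,P_m$ of degree $q$ over $\OO(\mathcal{T})$ such that
\begin{equation}\label{relation}
P_l(\tau_l)\in\mathfrak{h}\big(\Psi_q(x,\tau)c\big)+(\tau)^{q+1}
\end{equation}
in the ring $\OO(\mathcal{T})[\tau]$, for $l=1,\dots,m$.
\end{lemma}
\begin{proof}
For a point of $\mathcal{T}$, consider the ideal $I=\mathfrak{h}(\Psi c)\subset\mathbb{C}[[\tau]]$. By Nakayama's lemma, $I$ has colength greater than $q$ if and only if $I+(\tau)^{q+1}$ does. This is a closed condition, defined over $\Qbar$. The resulting closed subsets decrease with $q$, so for large $q$ they equal the locus of infinite colength. By Corollary \ref{expected} and Lemma \ref{codim}(2), this locus has no point over a Hodge generic point of $S$. After shrinking $T_\delta$, it is empty.

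The quotient of $\OO(\mathcal{T})[\tau]$ by the ideal in (\ref{relation}) is now a finite $\OO(\mathcal{T})$-module which is locally generated by $q$ elements. By the Cayley-Hamilton theorem, $\tau_l$ locally satisfies a monic equation of degree $q$. Since $\mathcal{T}$ is affine, a partition of unity combines these into a global monic equation.
\end{proof}

The proof works for all large $q$. We fix one $q$ for all charts and all $i$, and one $\delta$ on each chart. We also fix $\alpha$ such that $\delta^\alpha$ clears all denominators in $\omega$, in $\Psi_q$, and in chosen expressions for the relations (\ref{relation}).

\subsection{Auxiliary sections}\label{auxsection}

Fix $0\leq j<m$ and let $r=m-j$. Let $W_0\rightarrow S$ be the variety of isotropic $j$-planes $C$ with
$$C\subset\Fil^1,\qquad C\cap\Fil^2=0.$$
Let $W\rightarrow W_0$ be the variety of isotropic flags $C\subset C^+$ with $\dim C^+=j+1$. Let $\Sigma\subset W$ be the locus where $C$ and $C^+$ have the same image in $\Hbar$.

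The fibers of $W_0\rightarrow S$ are open in affine bundles over isotropic Grassmannians of $F^\perp/F$. The fibers of $W\rightarrow W_0$ are projective spaces or quadrics of positive dimension. Thus $W_0$ and $W$ are smooth and irreducible. The fiber of $\Sigma$ over $C$ consists of the isotropic lines in $C^\perp/C$ which are orthogonal to $F'\cap C^\perp$. The latter space embeds in $C^\perp/C$ as an isotropic subspace of dimension $r+1$. Hence $\Sigma$ has codimension $r+1$ in every fiber. As it is locally defined by $r+1$ equations, each of its components dominates $W_0$.

By the computation (\ref{derivative}), the variety $W$ has codimension $j$ in the bundle of isotropic flags and is transverse to the leaves. It inherits a foliation $\mathcal{F}$ of rank $r$, consisting of the horizontal lifts of the vectors $\xi$ for which $\theta(\xi)$ kills the image of $C$. As a vector bundle, $\mathcal{F}$ is pulled back from $W_0$. For a section $Q$ of a line bundle, we write $\ord_{\mathcal{F}}Q\geq l$ at a point if, in a local trivialization, all derivatives of $Q$ of order less than $l$ along vector fields in $\mathcal{F}$ vanish there.

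Let $\overline{W}\rightarrow\overline{W}_0$ be the closures in the flag bundles of $H$ over $\Sbar$. Put $\OO(1)=\det(C^+/C)^\vee$. Let $\mathcal{L}$ be an ample line bundle on $\overline{W}_0$ which is the product of $\det C^\vee$ and a line bundle from $\Sbar$.

\begin{lemma}\label{auxiliary}
For every positive integer $\kappa$, there are positive integers $e,e',\mu$, a section $Q$ of $\OO(e)\otimes\mathcal{L}^{e'}$ on $\overline{W}$, and a dense open subset $U'\subset S$ such that
\begin{enumerate}
\item $\ord_{\mathcal{F}}Q\geq\kappa e$ at every point of $\Sigma$;
\item $\ord_{\mathcal{F}}Q<\mu$ at every point of $W$ over $U'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I_l\subset\OO_W$ be the ideal of functions with $\ord_{\mathcal{F}}\geq l$ along the reduced subvariety $\Sigma$. Differentiating $l$ times gives an injection of $\OO_W$-modules
$$I_l/I_{l+1}\hookrightarrow\mathrm{Sym}^l\mathcal{F}^\vee|_\Sigma.$$
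Restrict to the generic fiber of $W\rightarrow W_0$, and let $\nu$ be its dimension. There $\mathcal{F}$ is trivial, and $\Sigma$ has dimension $\nu-r-1$. Membership in $I_{\kappa e}$ therefore imposes at most
$$(\kappa e)^r\cdot O(e^{\nu-r-1})=O(e^{\nu-1})$$
linear conditions on the sections of $\OO(e)$. The space of sections has dimension of order $e^\nu$, so there is a nonzero solution for large $e$. Clearing denominators gives a global section $Q$ for some $e'$. It satisfies (1), since all components of $\Sigma$ dominate $W_0$.

The closed subsets $\{\ord_{\mathcal{F}}Q\geq\mu\}$ stabilize for large $\mu$. Through a point of the stable subset passes an $r$-dimensional germ of a leaf on which $Q$ vanishes. But the zero locus of $Q$ in $W$ has codimension $j+1$ in the bundle of isotropic flags, and $r>m-j-1$. By Corollary \ref{expected}, the stable subset has no point over a Hodge generic point. This proves (2).
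\end{proof}

When $m=1$, we also need a variant. Take $W_0=S$, let $W$ be the bundle of isotropic $2$-planes $C^+$, and let $\Sigma$ be the locus $C^+\subset\Fil^1$. Here $r=1$, and $\Sigma$ has codimension $2$ in each fiber by Lemma \ref{codim}(1). Lemma \ref{auxiliary} holds in this setting with the same proof.

\section{Compactified strata}\label{compact}

We return to characteristic $p$. On a compactification of $Z_j$, the divisor of $a_j$ contains the closure of $Z_{j+1}$ together with other components. In this section we bound their multiplicities independently of $p$.

\subsection{Definitions}

Fix an effective divisor $\Delta_0$ on $\Sbar$ with $\Delta_0|_T\geq\dv(\delta)$ on every chart, and put
$$U_0=\Sbar\setminus\Delta_0\subset S.$$
Let $\Delta\geq\Delta_0$ be any divisor defined over $\Qbar$. From now on, $Z_j$ denotes the part of the stratum which lies outside $\Delta$. We call a constant \textit{absolute} if it depends neither on $p$ nor on $\Delta$.

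Embed $Z_j$ in the bundle of flags $E_1\subset\dots\subset E_j\subset E$ over $\Sbar_k$, and let $Y_j$ be the normalization of its closure. It may be disconnected, and for now it may be empty. On $Y_j$ we have subbundles $E_i\subset E$ for $i\leq j$ and $C_i=\Phi(E_{i-1})\subset H$ for $i\leq j+1$. With $L_i=E_i/E_{i-1}$ for $i\geq 1$, we have
$$C_i/C_{i-1}\cong L_{i-1}^{\otimes p}.$$
For $i\leq j$, the map $C_i\rightarrow\Hbar$ lands in $E_i$. Let $B_i$ be the divisor of the induced map
$$L_{i-1}^{\otimes p}\rightarrow L_i,$$
and put
$$\Delta_j=\Delta+B_1+\dots+B_j.$$
We use the symbol $\Delta_j$ in this sense for every $j$ occurring as a stratum index; when $j=0$ it means $\Delta$. The complement of $\Delta_j$ in $Y_j$ is $Z_j$. The maps $\sigma_j$ and $a_j$ are defined on all of $Y_j$.

\subsection{Order of contact}

Let $j<m$. Consider an arc $z:\operatorname{Spec}k[[s]]\rightarrow Y_j$ whose generic point lies in $Z_j$ and whose image $x$ in $\Sbar_k$ is not constant. Let $\operatorname{mult}(x)$ be the order along $x$ of the maximal ideal of the point $x(0)$. The order of a vector is the minimum of the orders of its entries.

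\begin{prop}\label{contact}
There is an absolute constant $M$ such that, for large $p$ and all such arcs,
$$\ord_z\sigma_j\leq M\big(\ord_z\Delta_j+\operatorname{mult}(x)\big).$$
\end{prop}
\begin{proof}
Put $b=\ord_z\Delta_j+\operatorname{mult}(x)$ and choose a chart containing $x(0)$. We compare the two points $z(s)$ and $z(s+u)$, where $u$ is a new variable.

For $w\geq1$, let $v$ be the monomial valuation on $k[[s,u]]$ with $v(s)=1$ and $v(u)=w$. For $g\in k[[s]]$, write $g'=g(s+u)$. Then $v(g')=v(g)$. Let
$$\tau_l=t_l'-t_l,\qquad l=1,\dots,m.$$
The number $v(\tau)$ depends continuously on $w$, equals $\operatorname{mult}(x)$ at $w=1$, and tends to infinity with $w$. We can therefore choose $w$ so that
$$v(\tau)=\rho,\qquad\text{where}\quad \rho=\big((q+1)m+2\alpha+1\big)b.$$

We first bound the variation of the flag. Let $y_i$ be standard affine coordinates for $E_i$ near $z(0)$. We claim that
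\begin{equation}\label{flagvariation}
v(y_i'-y_i)\geq\rho-ib,\qquad i\leq j.
\end{equation}
The bundle $C_i$ has a frame whose entries are power series in $t$ and $y_{i-1}$. By induction, these entries change by terms of valuation at least $\rho-(i-1)b$. Each coordinate in $y_i$ is a ratio $g/g_0$ of minors of this frame, where
$$v(g)\geq v(g_0)=\ord_z(B_1+\dots+B_i).$$
Since $v(g_0)\leq b$, the claim follows from the identity
$$\frac{g'}{g_0'}-\frac{g}{g_0}=\frac{g'-g}{g_0'}-\frac{g}{g_0}\cdot\frac{g_0'-g_0}{g_0'}.$$

Next we compare $C_{j+1}$ with its parallel transport. Work on the Grassmann bundle of $j$-planes in $E$, near the image of $z(0)$. Choose a regular invertible matrix $\gamma$ whose first $j+1$ columns $c$ span $C_{j+1}$. Let $\pi$ consist of the last $N-j-1$ rows of $\gamma^{-1}$, so that $\pi$ is the projection to $H/C_{j+1}$. For increments $\zeta=(\tau,\eta)$ of the coordinates $(t,y_j)$, consider the Taylor series
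$$\pi(t+\tau,y_j+\eta)\,\Psi_q(x,\tau)\,c(t,y_j).$$
Its coefficients become regular after multiplication by $\delta^\alpha$. It represents a section of $H/C_{j+1}$ which vanishes at $\zeta=0$ and is horizontal modulo $(\zeta)^q$. For $p>q$, it therefore has no terms of degree at most $q$.

Substitute the increments from $z(s)$ to $z(s+u)$. By (\ref{flagvariation}), they have valuation at least $\rho-mb$. Since $\rho\geq\alpha b$, the matrix $\Psi_q$ has nonnegative valuation. We obtain
$$\Psi_q\,c=c'g+\epsilon,\qquad v(g)\geq0,\qquad v(\epsilon)\geq(q+1)(\rho-mb)-\alpha b$$
for a square matrix $g$. The generators of $\mathfrak{h}(c'g)$ have valuation at least $\ord_z\sigma_j$, because $C_j$ maps to $E_j\subset E$.

Since $C_{j+1}\subset D_1$ is isotropic, the pair $(x,\gamma)$ is a point of $\mathcal{T}$ over $k((s))$. The relations (\ref{relation}) now give
\begin{equation}\label{lower}
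v\big(P_l(\tau_l)\big)\geq\min\big\{\ord_z\sigma_j-\alpha b,\ (q+1)(\rho-mb)-2\alpha b\big\}.
\end{equation}
By the choice of $\rho$, the second entry equals $q\rho+b$.

On the other hand, choose $l$ with $v(\tau_l)=\rho$. Factor $P_l$ over a finite extension of $k((s))$, and extend $v$ by the rule $v(\sum g_iu^i)=\min_i(v(g_i)+iw)$. Since $\tau_l$ is divisible by $u$, every root $\beta$ satisfies $v(\tau_l-\beta)\leq\rho$. Hence
$$v\big(P_l(\tau_l)\big)\leq q\rho.$$
Comparison with (\ref{lower}) gives $\ord_z\sigma_j\leq q\rho+\alpha b$, which is the required bound.
\end{proof}

In particular, $\sigma_j$ does not vanish along any curve in $Z_j$. Taking $\Delta=\Delta_0$ and using (\ref{loci}), we obtain the last assertion of Theorem \ref{countthm}.

\subsection{Residual divisor}

For $j<m$, let $\mathsf{X}\rightarrow\Sbar$ be the smooth bundle of flags
$$E_1\subset\dots\subset E_{j+1}\subset\Hbar,\qquad E_j\subset E.$$
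Over the dense open subset of $Z_j$ where $\sigma_j\neq0$, the image of $C_{j+1}$ in $\Hbar$ gives a lift to $\mathsf{X}_k$. Let $Y_j'$ be the normalization of the closure of this lift. It maps birationally to $Y_j$. On $Y_j'$ we define $L_{j+1}$, $B_{j+1}$ and $\Delta_{j+1}$ as before. The ideal of $B_{j+1}$ is generated by the entries of $\sigma_j$.

Consider the projection
$$a:L_{j+1}\rightarrow L_0.$$
Outside $\Delta_{j+1}$, its zero scheme is $Z_{j+1}$. The closure of $Z_{j+1}$ in $Y_j'$ has normalization $Y_{j+1}$. Hence
\begin{equation}\label{residual}
\dv(a)=[Y_{j+1}]+R_j,
\end{equation}
where $R_j$ is an effective Weil divisor supported on $\Delta_{j+1}$.

\begin{prop}\label{residualbound}
After enlarging the absolute constant $M$, we have $R_j\leq M\Delta_{j+1}$ for large $p$.
\end{prop}
\begin{proof}
Let $\Gamma$ be a component of $R_j$. Its image in $\mathsf{X}_k$ has the same dimension as $Z_{j+1}$ and is disjoint from the lift of $Z_{j+1}$. So a general point of this image lies outside the closure of that lift. Take an arc $z$ transverse to $\Gamma$ at a general point, and put $b=\ord_z\Delta_{j+1}\geq 1$. We show that if $\ord_za$ is too large, then $z(0)$ lies in the closure after all.

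Cover the fiber of $\mathsf{X}$ by finitely many affine spaces over $\mathbb{Z}$, with coordinates $y$, on which the tautological bundles are trivial. In such a chart, $a$ and the projections $\pi_i:\Hbar\rightarrow\Hbar/E_i$ are polynomial in $y$. Near the image of $z(0)$, choose an invertible matrix $\gamma$ whose first $i$ columns $c_1,\dots,c_i$ span $C_i$, for each $i\leq j+1$. Consider the system
\begin{equation}\label{system}
\pi_i\bar c_i=0\quad(1\leq i\leq j+1),\qquad a=0.
\end{equation}
Its solutions outside $\Delta$ at which $\bar c_1,\dots,\bar c_{j+1}$ are independent form the lift of $Z_{j+1}$. The arc $z$ satisfies all equations except the last. Since the $C_i$ are horizontal, the Jacobian matrix of (\ref{system}) along $z$ is
$$J=\big((d\pi_i)\bar c_i+\pi_i\overline{\omega c_i},\ da\big).$$
This expression is a function of $(x,y,\gamma)$ which does not depend on $p$.

We claim that $J$ is surjective at every solution $(x,y,\gamma)$ of (\ref{system}) at which $\delta\neq0$ and the $\bar c_i$ are independent. Moving $E_{j+1}$ out of $E$ gives $da\neq0$. The tangent vectors which move the flag inside $E$ have $da=0$, and they map onto $\bigoplus_iE/E_i$. Finally, a vector $\xi$ in the direction of the base has $da=0$, and its $i$-th component has image $-\theta(\xi)\bar c_i$ in $L_0$. These $j+1$ images are arbitrary, since $\theta$ is an isomorphism. This proves the claim.

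By the Nullstellensatz, there is an absolute constant $M_1\geq1$ with the following property. For each maximal minor $g$ of $(\bar c_1,\dots,\bar c_{j+1})$, the power $(\delta g)^{M_1}$ lies in the ideal generated by the equations (\ref{system}) and the maximal minors of $\delta^\alpha J$. For a suitable $g$, we have $\ord_z(\delta g)\leq b$.

Suppose that $\ord_za>2M_1b$. Then some maximal minor of $J$ has order at most $M_1b$ along $z$. By Newton's lemma, there is an arc in $\mathsf{X}_k$ which solves (\ref{system}) exactly and agrees with $z$ modulo $s^{M_1b+1}$. Neither $g$ nor the local equation of $\Delta$ vanishes identically on this arc, so its generic point lies in the lift of $Z_{j+1}$. This contradicts the choice of $z(0)$.
\end{proof}

\section{Proof of Theorem \ref{countthm}}\label{count}

We compute the degree of $Y_j$ by induction on $j$. The auxiliary sections show that the error at each step is a small fraction of the main term. We finish by removing the points of $Z_m$ of infinite height.

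\subsection{Degree bounds}

For $\mathbb{Q}$-Cartier classes on $Y_j$ or $Y_j'$, write $\beta\preceq\beta'$ if $\beta'-\beta$ is pseudoeffective on each component. Fix an ample divisor $A$ on $\Sbar$ such that $A-\lambda$ is ample and $\Hbar^\vee(A)$ is globally generated. The letter $K$ denotes absolute constants. We call a class \textit{bounded} if it is a difference of two nef classes which are both $\preceq KA$. Put
$$\ell_i=-p^{-i}c_1(L_i).$$
Then $\ell_0=\lambda$, and we have the equalities of classes
\begin{equation}\label{classes}
B_i=p^i(\ell_{i-1}-\ell_i),\qquad [Y_{j+1}]+R_j=p^{j+1}\ell_{j+1}-\lambda.
\end{equation}

\begin{lemma}\label{bounded}
We have $\ell_i\preceq\lambda$. The classes $\ell_i$ are bounded, and $B_i\preceq Kp^iA$.
\end{lemma}
\begin{proof}
The first statement holds because the $B_i$ are effective. The class $\lambda$ is bounded, since $A\pm\lambda$ are ample. Since $E_i$ is a subbundle of $\Hbar$, the class
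$$N_i=p^{-i}\big(iA-c_1(E_i)\big)=p^{-i}\Big(iA+\sum_{l=1}^ip^l\ell_l\Big)$$
is nef, and $N_i\preceq KA$. For $i\geq1$ we have
$$\ell_i=N_i-p^{-1}N_{i-1}-p^{-i}A,$$
so $\ell_i$ is bounded. The last statement follows from (\ref{classes}).
\end{proof}

Let $A'$ be an ample $\mathbb{Q}$-divisor on $\Sbar$ with $A'-\lambda$ ample. By (\ref{classes}), we have $\dv(a)\preceq p^{j+1}A'$. Induction gives
\begin{equation}\label{degree}
\int_{Y_j}(A')^{m-j}\leq p^{j(j+1)/2}\int_{\Sbar}(A')^m.
\end{equation}
Take $\Delta=\Delta_0$, $j=m$, and $A'=\lambda+\varepsilon A$, which is ample modulo large primes for each fixed rational $\varepsilon>0$. Letting $\varepsilon$ tend to zero, we obtain the upper bound in Theorem \ref{countthm}.

We record a second consequence. Let $r=m-j$, and let $D$ be an effective Weil divisor on $Y_j'$ which is at most a Cartier divisor of class $\preceq\eta A$. If $\beta$ is a product of $r-1$ bounded classes, then
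\begin{equation}\label{small}
\Big|\int_{D}\beta\,\Big|\leq K\eta\,p^{j(j+1)/2}.
\end{equation}
To see this, expand $\beta$ into products of nef classes. Replace $D$ by $\eta A$, then replace the nef factors by $KA$ one at a time, and apply (\ref{degree}). In the same way, a product of $r$ bounded classes has degree at most $Kp^{j(j+1)/2}$ in absolute value.

\subsection{Degree of the strata}

Fix $U\subset U_0$ and a positive integer $\kappa$. For each $j<m$, choose a section $Q$ and an open set $U'$ as in Lemma \ref{auxiliary}. If $m=1$, do the same for the variant. Choose $\Delta\geq\Delta_0$ whose complement lies in $U$ and in all these open sets. The letter $K'$ denotes constants which may depend on these choices but not on $p$. Absolute constants do not depend on them.

\begin{prop}\label{gcd}
For $j<m$ and large $p$, we have on $Y_j'$
$$\Delta_{j+1}\preceq\Big(\frac{M}{\kappa}\,p^{j+1}+K'p^j\Big)A.$$
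\end{prop}
\begin{proof}
The pair $C_j\subset C_{j+1}$ defines a morphism $Y_j\rightarrow\overline{W}_k$ which embeds $Z_j$ in $W_k$. Both subbundles are horizontal and $\dim Z_j=r$, so the tangent bundle of $Z_j$ is the restriction of $\mathcal{F}$. Derivatives along $\mathcal{F}$ thus restrict to derivatives on $Z_j$.

By Lemma \ref{auxiliary}(2), the section $Q$ does not vanish identically on any component of $Z_j$. Since
$$-c_1(C_{j+1}/C_j)=p^{j+1}\ell_j,\qquad -c_1(C_j)=\sum_{i<j}p^{i+1}\ell_i,$$
its divisor on $Y_j$ satisfies
$$\dv(Q)\preceq(ep^{j+1}+K'p^j)A.$$
The zeros of $\sigma_j$ in $Z_j$ map to $\Sigma$. By Lemma \ref{auxiliary}(1), the divisor of $Q$ has multiplicity at least $\kappa e$ at each of them, provided that $p>\kappa e$.

We claim that
\begin{equation}\label{key}
B_{j+1}\leq\frac{M}{\kappa e}\dv(Q)+2M\Delta_j.
\end{equation}
Let $z$ be an arc transverse to a component of $B_{j+1}$ at a general point, and let $x$ be its image in $\Sbar_k$. The coefficient of this component is $\ord_z\sigma_j$.

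If $\ord_z\Delta_j=0$, then $x(0)$ is a zero of $\sigma_j$ in $Z_j$. In this case,
$$\kappa e\operatorname{mult}(x)\leq\ord_zQ.$$
Otherwise, we have $\operatorname{mult}(x)\leq\ord_z\Delta_j$. This is clear if $x(0)\in\Delta$. If not, let $i$ be the first index with $z(0)\in B_i$. Then the arc $x$ lies in $Z_{i-1}$, and $\sigma_{i-1}$ vanishes at $x(0)$, so
$$\operatorname{mult}(x)\leq\ord_x\sigma_{i-1}=\ord_zB_i.$$
In both cases, (\ref{key}) follows from Proposition \ref{contact}. Since $\Delta_j\preceq K'p^jA$ by Lemma \ref{bounded}, this proves the proposition.
\end{proof}

Now consider the normalized degrees
$$I_j=p^{-j(j+1)/2}\int_{Y_j}\ell_j^{\,m-j}.$$
The first and last of these are
$$I_0=\vol(S),\qquad I_m=p^{-m(m+1)/2}\,\#Z_m.$$
Applying (\ref{classes}) on $Y_j'$, we find
\begin{align*}
\int_{Y_{j+1}}\ell_{j+1}^{\,r-1}
&=p^{j+1}\int_{Y_j'}\ell_{j+1}^{\,r}-\int_{Y_j'}\lambda\,\ell_{j+1}^{\,r-1}-\int_{R_j}\ell_{j+1}^{\,r-1},\\
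p^{j+1}\int_{Y_j'}\ell_{j+1}^{\,r}
&=p^{j+1}\int_{Y_j}\ell_j^{\,r}-\sum_{i=0}^{r-1}\int_{B_{j+1}}\ell_j^{\,i}\,\ell_{j+1}^{\,r-1-i}.
\end{align*}
Both $B_{j+1}$ and $R_j$ are at most $M\Delta_{j+1}$, the latter by Proposition \ref{residualbound}. Proposition \ref{gcd} and (\ref{small}) therefore give
$$|I_{j+1}-I_j|\leq\frac{K}{\kappa}+\frac{K'}{p}.$$
Summing over $j$, we conclude that
\begin{equation}\label{lowerbound}
\#Z_m\geq\Big(\vol(S)-\frac{K}{\kappa}-\frac{K'}{p}\Big)p^{m(m+1)/2}.
\end{equation}

\subsection{Fibers of infinite height}

On $Z_m$ we have $C_{m+1}=D_1$. By (\ref{loci}), a point of $Z_m$ has height $m+1$ unless it lies in the closed subset
$$\Theta=\{D_1\subset\Fil^1\}\subset\Sbar_k.$$

Suppose that $m\geq2$. Each point of $Z_m\cap\Theta$ is isolated in $\Theta$. Indeed, $a_j$ vanishes on $Z_j\cap\Theta$, so near such a point $\Theta$ is contained in each $Z_j$ in turn. The set $\Theta$ lies in the divisor of $a_0$, which has degree at most $Kp$. On this divisor it is the zero locus of the map $E^{(p)}\rightarrow L_0$. As $E^\vee(A)$ is globally generated, it is cut out there by sections of $L_0(pA)$. Bezout's inequality gives
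$$\#(Z_m\cap\Theta)\leq Kp^m=o\big(p^{m(m+1)/2}\big).$$

Suppose that $m=1$. Evaluate the section $Q$ from the variant in section \ref{auxsection} on the horizontal isotropic plane $D_1$. As in the proof of Proposition \ref{gcd}, we obtain a nonzero section of a line bundle on $\Sbar_k$ of degree at most $Kep+K'$. It vanishes to order at least $\kappa e$ at each point of $\Theta\setminus\Delta$. Hence
$$\#(Z_1\cap\Theta)\leq\frac{Kp}{\kappa}+K'.$$

In both cases, (\ref{lowerbound}) gives
$$\liminf_{p\rightarrow\infty}\ p^{-m(m+1)/2}\,\#\{x\in U(k):h(\mathcal{X}_x)=m+1\}\geq\vol(S)-\frac{K}{\kappa}.$$
Since $\kappa$ is arbitrary and $K$ does not depend on it, this matches the upper bound. Theorem \ref{countthm} follows, and with it Theorem \ref{mainthm} and Corollary \ref{cicor}. \qed

\end{document}
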